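# On critical cycles of the renormalization group operator for shearless tori with quadratic irrational winding numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every quadratic irrational winding number $\omega$, the renormalization group operator (RGO) for area-preserving maps is shown to have infinitely many inequivalent real-analytic critical cycles with a shearless invariant torus. For $\omega=\sqrt2-1$ these cycles have the half-turn symmetry of the standard nontwist map. Their scaling factors are determined asymptotically. The proof uses no computer.

---

Field lines in plasmas with reversed magnetic shear, and particles advected by a jet, are modeled by area-preserving maps whose winding number profile has an extremum. The invariant torus at the extremum, called *shearless*, is often the last barrier to transport [1].

At its breakup such a torus is observed to be self-similar, which is attributed to a critical cycle of an RGO [2,3]. Numerical studies give a cycle of period 12 for noble winding numbers [1,3–5]. For $\omega=\sqrt2-1=[0,2,2,\ldots]$, Fuchss, Wurm and Morrison found a cycle of period 4 [6]. Existence has been proved, with computer assistance, for the golden mean torus in the twist case [7,8], where further cycles are known numerically [9,10]. We know of no published existence proof for a shearless torus.

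The usual indicator of breakup is Greene's residue $(2-\mathrm{Tr}\,DM^q)/4$ of an orbit of period $q$ of the map $M$ [11]. Residues of orbits approaching a smooth torus tend to zero, while at a critical torus they cycle through nonzero values.

To define the RGO, let $M$ be the lift of a cylinder map with an invariant torus $\Gamma$ of winding number $\omega=[0,a_1,a_2,\ldots]$, and let $T$ be the translation by one turn. Put
$$U_0=T^{-1},\qquad U_1=M,\qquad U_{j+1}=U_j^{a_j}U_{j-1}.$$
The RGO sends $(U_{j-1},U_j)$ to $(U_j,U_{j+1})$ and rescales the coordinates. Its orbit ends in a *cycle* if, near $\Gamma$, $BU_{j+\ell}B^{-1}=U_j$ for some $\ell\ge1$, all large $j$, and an analytic rescaling $B$ of constant Jacobian. Two cycles are *equivalent* if they contain pairs that are analytically conjugate near their tori.

We call $\Gamma$ *shearless* if it is preserved by a symmetry of $M$ that exchanges its two sides. For a smooth torus this forces the shear to vanish, and it is how the shearless torus of the standard nontwist map (SNM) is identified [12].

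In this letter we prove the following.

**Theorem.** *Let $\omega\in(0,1)$ be a quadratic irrational. For infinitely many even integers $N$ there is a real-analytic area-preserving map $M$, defined near a shearless torus $\Gamma$ of winding number $\omega$, with these properties.*

*(a) The RGO orbit of $M$ ends in a cycle. Its rescaling $B$ has a fixed point on $\Gamma$ with multipliers $\alpha\asymp\log N$ and $\beta=N^{7/2+o(1)}$.*

*(b) Hyperbolic periodic orbits accumulate on $\Gamma$ from both sides, all with the same nonzero residue.*

*(c) The motion on $\Gamma$ is conjugate to the rotation by $\omega$. The optimal Hölder exponent of the conjugating parametrization is $(1+o(1))\log\log N/\log N$.*

*Infinitely many of these cycles are inequivalent. For $\omega=\sqrt2-1$ one can take $\ell=2n$ and $N=\omega^{2n}+\omega^{-2n}$ with any large odd $n$, and $M$ commutes with the SNM symmetry $(x,y)\mapsto(x+\frac12,-y)$.*

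These cycles are different from the one computed in Ref. [6], whose existence remains unproved. We also do not prove that they are hyperbolic.

The proof has two parts. We first construct a self-similar pair of commuting maps for the number $\rho<1$ defined by $\rho+1/\rho=N$. We then pass to a subgroup of the group they generate, which changes the winding number to $\omega$. The second step extends the use of maps with extra periodicity by Greene and Mao [9]. The first combines the idea of Chirikov's separatrix map [13] with passage near a parabolic point, as in the work of Lavaurs [14].

&nbsp;

Let $N$ be large and even, and put $L=\log N$. Our model is built from
$$S(x,y)=(x+\pi,-y),\quad D_a(x,y)=\Big(x+\frac{a+y^2}{2},\,y\Big),\quad R_\tau(x,y)=(x,\,2\sqrt\tau\sin x-y).$$
The map $G_{\tau,a}=D_aR_\tau D_a$ has Jacobian $-1$ and commutes with $S$. The product $SG_{\tau,a}$ is conjugate to the SNM.

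We consider the class of maps $G=G_{\tau,a}P$ with
$$2L\le \pi/\tau\le5L,\qquad |a|\le C_0L^{-2},\tag{1}$$
where the constant $C_0$ is fixed below. The map $P:(x,y)\mapsto(X,Y)$ is given by $X=x+u_Y(x,Y)$, $y=Y+u_x(x,Y)$. Here $u$ is real-analytic, $u\circ S=-u$, and $|u|\le N^{-1/2}$ on
$$\mathcal D=\{|\mathrm{Im}\,x|<\tfrac12\log L,\ |y|<3\}.$$
Every area-preserving map near the identity that commutes with $S$ has an odd generating function $u$, because the closed form $(y-Y)dx+(X-x)dY$ is odd under $S$.

All estimates below are uniform in this class. All constructions are real for real arguments and continuous in $(\tau,a,u)$.

**Proposition.** *For every large even $N$ there are a map $G$ in this class and an analytic map $\Psi$ of constant Jacobian such that*
$$\Psi S=G\Psi,\qquad \Psi G=S^{-1}G^N\Psi.\tag{2}$$

Put $w=y/\sqrt\tau-\sin x$. In the coordinates $(x,w)$ the map $R_\tau$ becomes $R(x,w)=(x,-w)$, and $S$ keeps its form. With $s=\sin x$ and $c=\cos x$, Taylor expansion of $G$ gives
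$$\begin{aligned}x'&=x+a+\tau(s^2+w^2)+\tau^2c(s-w)(s+w)^2+\cdots,\\ w'&=-w+2\tau scw+\cdots.\end{aligned}\tag{3}$$
Write $\phi_K^t$ for the flow $\dot x=K_w$, $\dot w=-K_x$, and $\phi_K=\phi^1_K$. On bounded sets,
$$G=R\,\phi^\tau_{H_0+\mu w}+O(\tau^2),\qquad H_0=w\sin^2x+w^3/3,\qquad\mu=a/\tau.\tag{4}$$

The flow of $H_0$ has the orbit $w=0$, $x=x_0(t)=\pi/2+\arctan t$. It joins the degenerate equilibria $x=0$ and $x=\pi$, which are identified by $S$. We call a neighborhood of these points the *gate*. There $G$ is integrable to high accuracy, by Neishtadt's averaging method [15].

**Lemma 1.** *There is a small $r>0$ such that, for large $N$ and $|x|,|w|\le3r$,*
$$\Phi^{-1}G\Phi=R\,\phi_H^\tau+O(N^{-100}).$$
*Here $\Phi=\mathrm{id}+O(\tau^2)$ preserves area, $H$ is odd in $w$, and $H=H_0+\mu w+O(\tau)$. Neither $r$ nor these constants depend on $C_0$.*

*Proof.* For large $N$ we have $|\mu|\le r^2$. Divide $x$ and $w$ by $r$. On the polydisc of radius 5, the vector field of $\tau(H_0+\mu w)$ is then bounded by $\kappa=C\tau r$, with $C$ absolute.

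Suppose that a conjugate of $G$ equals $R\phi_KP_1$, where $K$ is odd in $w$ with vector field at most $2\kappa$, and $P_1$ preserves area with $\|P_1-\mathrm{id}\|\le\epsilon\le\kappa$. Split the generating function of $P_1$ into parts $u_o$ and $u_e$, odd and even in $w$, and set $\chi=-u_e/2$. Since $\phi_\chi^{-1}R=R\phi_\chi$, conjugation by $\phi_\chi$ gives
$$R\,\phi_\chi\phi_KP_1\phi_\chi=R\,\phi_{K+u_o}P_2.$$
The terms of first order in $P_2-\mathrm{id}$ cancel up to commutators with $K$. Cauchy's estimate therefore gives $\|P_2-\mathrm{id}\|\le C\epsilon\kappa/\delta$ on a polydisc smaller by $\delta\ge C\kappa$.

Take $\delta$ to be a fixed multiple of $\kappa$, so that the error is halved. Starting from (4), perform $\lceil150L\rceil$ steps. The total loss of radius is $O(L\tau r)=O(r)$, which is less than 1 for small $r$. ∎

Write $H=v(x)w+v_1(x)w^3+O(w^5)$ and $m=\min_{[-r,r]}v$. Then $v_1=\frac13+O(\tau)$ and $m=\mu+O(\tau)$. We fix $C_0$ so large that $\pm m\ge\tau$ when $a=\pm C_0L^{-2}$.

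Next we introduce time and energy coordinates on the two sides of the gate. Let $\sigma(t,h)=(t+\tau,-h)$ and $t_0=\cot r$. Let $z(\pm r,h)$ be the point near $w=0$ with $x=\pm r$ and $H=h$. Since $R$ commutes with the flow of $H$, the area-preserving charts
$$\Phi\,\phi_H^{t+t_0}z(r,h)\qquad\text{and}\qquad S\,\Phi\,\phi_H^{t-t_0}z(-r,-h)\tag{5}$$
conjugate $G$ to $\sigma+O(N^{-99})$. They are defined on complex squares of half-side 4 about $t=-t_0$ and $t=t_0$ respectively, for $h$ in a small fixed disc.

**Lemma 2.** *On squares of half-side 2 and a smaller disc, the charts (5) are within $O(N^{-90})$ of area-preserving charts $W_-$ and $W_+$ that satisfy $GW_\pm=W_\pm\sigma$ exactly.*

*Proof.* Center the square at 0, and write $G=\sigma+d$ in the chart. After separating even and odd parts in $h$, the linearized conjugacy equation becomes a set of scalar equations $\psi(t+\tau)\mp\psi(t)=b(t)$.

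Write $b=e^{-t^2}(b_1+b_2)$, where $b_1$ and $b_2$ are the Cauchy integrals of $e^{t^2}b$ over the left and right halves of the boundary. Sum the first term along $t+j\tau$ and the second along $t-j\tau$, with the appropriate signs. This gives a solution bounded by $C\|b\|/(\tau\delta)$ on a square smaller by $\delta$, and the equation extends it to the $\tau$-translate of that square.

Conjugation by $\mathrm{id}+\psi$ replaces $\|d\|$ by $C\|d\|^2/(\tau\delta^2)$. Iteration with geometrically decreasing $\delta$ converges to an exact conjugacy. Its Jacobian $J$ satisfies $J\circ\sigma=J$, so the map $(t,h)\mapsto(t,\int_0^hJ\,dh)$ commutes with $\sigma$. Composing with the inverse of this map restores area preservation. ∎

Extend $W_-$ forward and $W_+$ backward by iterating $G$. By (4) and Gronwall's inequality, they remain $O(\tau)$-close to time and energy charts of $H_0$ for $|\mathrm{Im}\,t|\le9/10$ and small $h$. In particular $W_\pm(t,0)=(x_0(t),0)+O(\tau)$. Hence
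$$E=W_+^{-1}W_-=(t+g(t,h),\,h+f(t,h))$$
is defined and bounded for $|\mathrm{Re}\,t|\le3$, $|\mathrm{Im}\,t|\le4/5$ and $h$ in a fixed disc.

The map $E$ preserves area and commutes with $\sigma$. Thus $g(t,0)$ has period $\tau$, and $f(t+\tau,0)=-f(t,0)$. Translate the time in $W_+$ by a real amount $O(\tau)$ so that $g(t,0)$ has mean zero. This replaces $t_0$ in the second chart (5) by some $t_1=t_0+O(\tau)$.

Let $f_1$ be the Fourier coefficient of $e^{i\pi t/\tau}$ in $f(t,0)$. Analyticity in the strip gives, for $|\mathrm{Im}\,t|\le1/2$,
$$\begin{gathered}|f_1|\le Ce^{-4\pi/(5\tau)},\qquad |g(t,0)|\le Ce^{-2\pi(4/5-|\mathrm{Im}\,t|)/\tau},\\ |f(t,0)-f_1e^{i\pi t/\tau}-\bar f_1e^{-i\pi t/\tau}|\le Ce^{-3\pi(4/5-|\mathrm{Im}\,t|)/\tau}.\end{gathered}\tag{6}$$

We also need $f_1$ not to be too small. Following Lazutkin's approach [16], we examine the singularity of $x_0$ at $t=i$. Positivity arguments related to the one below appear in Ref. [17].

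**Lemma 3.** *For large $N$, $|f_1|\ge e^{-3\pi/(2\tau)}$.*

*Proof.* Suppose that the inequality fails for a sequence of maps with $N\to\infty$. Let $y_\pm$ be the $y$-components of $W_\pm(t,0)$. By (6),
$$|y_--y_+|\le Ce^{-3\pi/(2\tau)}\qquad(-2\le t\le2).\tag{7}$$

*Step 1: continuation toward the singularity.* Put $\zeta=(1+it)/\tau$, so that one iteration adds $i$ to $\zeta$. Along $W_-(t,0)$, with $0\le\mathrm{Im}\,t<1$, follow the quantities $\xi=-\cot x$ and $\eta=\tau^{3/2}H_0(x,w)$. Initially, near $t=-t_0$, we have $\xi-t=O(\tau)$ and $\eta=O(\tau^{5/2})$.

Assume for the moment that
$$|\zeta|\ge C_1,\qquad|\xi-t|\le\tau|\zeta|/10,\qquad|w|\le|s|/10,\tag{8}$$
with $C_1$ large. Then the point lies well inside $\mathcal D$, and
$$|s|^{-2}\asymp\tau|\zeta|,\qquad |c|\le C|s|,\qquad |w/s|\asymp|\eta||\zeta|^{3/2}.$$
The remainders in (3), including the effect of $P$, are $O(|\zeta|^{-3}+\tau^2)$ and $O(|s||\zeta|^{-2})$. On $w=0$ the first line of (3) agrees to second order with the flow $\dot x=\sin^2x$, for which $\dot\xi=1$. Consequently
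$$\eta'=-\eta+O(|\zeta|^{-7/2}),\qquad \xi'=\xi+\tau+\tau\,O\big(|\zeta|^{-2}+|\eta|^2|\zeta|^3+\tau\big).$$

We sum these estimates along the orbit, which has $O(1/\tau)$ steps. For $\mathrm{Re}\,\zeta\ge C_1$ and $\mathrm{Im}\,\zeta\le3$ we obtain
$$\eta=O(|\zeta|^{-5/2}),\qquad\xi-t=O(\tau).\tag{9}$$
For $\mathrm{Im}\,\zeta>3$ we obtain
$$|\eta|\le C(\mathrm{Re}\,\zeta)^{-5/2},\qquad|\xi-t|\le C\tau\big(1+(\mathrm{Re}\,\zeta)^{-5}|\zeta|^4\big).$$
If $C_1$ is large, these bounds reproduce (8) by induction, both in the region of (9) and up to every point of
$$\Omega=\{C_1|\zeta|^{3/5}\le\mathrm{Re}\,\zeta\le1/\tau,\ |\mathrm{Im}\,\zeta|\le2/\tau\}.$$
The same argument applies to $W_+$, with $G^{-1}$ in place of $G$. Thus $y_\pm$ are analytic and bounded by 1 on $\Omega$.

*Step 2: the limit equation.* Multiply $y_--y_+$ by
$$\exp\Big[\frac{4\pi}3\Big(\zeta+\frac{\tau^2\zeta^3}{10}\Big)-C_2\zeta^{3/5}\Big].$$
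The real part of $\zeta+\tau^2\zeta^3/10$ is at most $1.1\,\mathrm{Re}\,\zeta$ on $\Omega$, and is negative on the sides $|\mathrm{Im}\,\zeta|=2/\tau$. The product is bounded on the curved side if $C_2$ is large. It is bounded on $\mathrm{Re}\,\zeta=1/\tau$ by (7), since $1.1\cdot\frac43<\frac32$. By the maximum principle it is bounded on $\Omega$.

Pass to a subsequence along which $y_\pm$ converge to analytic functions $Y_\pm$ on $\{\mathrm{Re}\,\zeta>C_1,\ \pm\mathrm{Im}\,\zeta>-3\}$. By (9) and the bound just proved,
$$Y_\pm=(2\zeta)^{-1/2}+O(|\zeta|^{-3/2}),\qquad Y_--Y_+=O(e^{-1.3\pi\mathrm{Re}\,\zeta}),$$
the second estimate holding for $|\mathrm{Im}\,\zeta|<3$.

Along an orbit of $G_{\tau,a}$, let $x_{j+1/2}$ be the angle at which $R_\tau$ acts. Then
$$y_{j+1}+y_j=2\sqrt\tau\sin x_{j+1/2},\qquad x_{j+1/2}-x_{j-1/2}=a+y_j^2.$$
For fixed $\zeta$ we have $\mathrm{Im}\,x\to+\infty$, so $2\sin x\sim ie^{-ix}$, while $a$ and $P$ disappear in the limit. Both $Y_\pm$ therefore solve
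$$Y(\zeta+i)+Y(\zeta)=e^{-iY(\zeta)^2}\,[Y(\zeta)+Y(\zeta-i)].\tag{10}$$

For $\pm\mathrm{Im}\,\zeta>0$ and a large constant $C_3$, define
$$Y(\zeta)=Y_\pm(\zeta)+\frac{e^{-5\pi\zeta/4}}{2\pi i\,\zeta}\int_{C_3}^\infty\frac{z\,e^{5\pi z/4}\,(Y_--Y_+)(z)}{z-\zeta}\,dz.$$
The jumps across the real axis cancel, so $Y$ is analytic in a right half-plane. The added term is $O(|\zeta|^{-2}e^{-5\pi\mathrm{Re}\,\zeta/4})$, as one sees near the axis by moving the contour. Hence $Y$ has the same asymptotics as $Y_\pm$ and solves (10) up to $O(e^{-5\pi\mathrm{Re}\,\zeta/4})$.

*Step 3: positivity.* Put $Z(\zeta)=Y(\zeta+\frac i2)+Y(\zeta-\frac i2)$ and $V=-Z'/Z=O(1/|\zeta|)$. Logarithmic differentiation of (10) gives
$$V(\zeta+\tfrac i2)-V(\zeta-\tfrac i2)=i(Y^2)',$$
up to an error $O(|\zeta|e^{-5\pi\mathrm{Re}\,\zeta/4})$.

Denote inverse Laplace transforms by hats. The function $\hat V$ is locally square integrable, and $\hat Y$ is continuous for $k>0$. Moving the inversion contour to $\mathrm{Re}\,\zeta=1/k$ shows that
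$$\hat Y(k)=(2\pi k)^{-1/2}+d(k),\qquad d=O(k^{1/2}).$$
By the Paley–Wiener theorem the error term has a transform supported in $k\ge5\pi/4$. Thus, for $0<k<5\pi/4$,
$$\hat Z=2\cos(k/2)\,\hat Y,\qquad\hat V=\frac{k/2}{\sin(k/2)}\,\hat Y*\hat Y,\qquad k\hat Z=\hat V*\hat Z.\tag{11}$$

This system is invariant under complex conjugation, and under multiplication of all three functions by $e^{\lambda k}$ with $\lambda\in\mathbb C$. Near $k=0$ it gives
$$k\,d(k)=\tfrac32\int_0^kd+O(k^{5/2}),$$
so $d=\mathrm{const}\cdot k^{1/2}+O(k^{3/2})$. Choose $\lambda$ to make the constant zero.

The difference $\Delta$ between $\hat Y$ and its complex conjugate is then $O(k^{3/2})$. In the norm $\sup_{k\le k_0}k^{-3/2}|\Delta|$, system (11) gives $\|\Delta\|\le(\frac35+O(k_0))\|\Delta\|$. So $\Delta=0$ near 0, and then on $(0,\pi)$ by uniqueness for Volterra equations.

Now $\hat Z$ is real and is positive near 0. By the first equation in (11) it vanishes at $\pi$. Let $k_1\le\pi$ be its first zero. On $(0,k_1)$ the functions $\hat Z$, $\hat Y$ and $\hat V$ are all positive. The last equation in (11) then gives $\hat Z(k_1)>0$, a contradiction. ∎

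&nbsp;

It remains to follow orbits through the gate. Let $m>0$. Then $v\asymp m+(x-x_m)^2$ on $[-r,r]$, where $x_m=O(\tau)$ is the minimum point. For $|h|\ll m^{3/2}$ the level $H=h$ is the graph
$$w=h/v-v_1h^3/v^4+O(|h|^5/v^7).$$
The time of flight from $x=-r$ to $x=r$ is the even function
$$\Theta(h)=\partial_h\!\int_{-r}^rw\,dx=\Theta_0-Ah^2+O(|h|^4m^{-13/2}),\tag{12}$$
where
$$\Theta_0=\int_{-r}^r\frac{dx}v\asymp m^{-1/2},\qquad A=3\int_{-r}^r\frac{v_1\,dx}{v^4}\asymp m^{-7/2}.$$
We define the renormalized parameters by
$$a'=\frac\pi\tau\,(N\tau-\Theta_0-t_0-t_1),\qquad\tau'=\frac{\pi A|f_1|^2}{\tau}.$$
If $|a'|\le2$, then $\Theta_0=N\tau+O(1)$, so $m\asymp(N\tau)^{-2}$ and $A\asymp(N\tau)^7$.

Choose $t_*\in[0,2\tau)$ so that $f_1e^{i\pi t_*/\tau}=i|f_1|$, and put
$$\Lambda(x,y)=\Big(t_*+\frac{\tau x}\pi,\ \sqrt{\frac\tau{\pi A}}\;y\Big),\qquad\Psi=W_-\Lambda D_{a'}.$$
Then $\Psi$ has constant Jacobian and $\Psi S=G\Psi$.

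**Lemma 4.** *Suppose that $|a'|\le2$ and $\tau/2\le\tau'\le2\tau$. Then*
$$\Psi^{-1}S^{-1}G^N\Psi=G_{\tau',a'}P',$$
*where $P'$ has an odd generating function $u'=O(N^{-3/4})$ on the domain obtained from $\mathcal D$ by increasing both bounds by 1. Moreover, for $0\le j\le N$, the map $G^j\Psi$ sends a fixed complex neighborhood of $\mathcal Q=[-20,20]\times[-2,2]$ into a ball of radius $O(\tau)$ in $(x,w)$. The ball is centered on the segment $w=0$, $\pi/2\le x\le3\pi/2$.*

*Proof.* The return map commutes with $S$, so it suffices to consider bounded $\mathrm{Re}\,x$. The relevant points then have $|t|=O(\tau\log L)$ and $|h|=O(\sqrt{\tau/A})=N^{-7/2+o(1)}$.

The identity $(1+g_t)(1+f_h)-g_hf_t=1$, together with (1) and (6), gives $f_h(t,0)=O(N^{-3/2})$. Hence at these points
$$E(t,h)=\big(t+O(N^{-3}),\ h+f_1e^{i\pi t/\tau}+\bar f_1e^{-i\pi t/\tau}+O(N^{-9/2})\big).\tag{13}$$
Since $\sqrt{\tau'}\sin x$ is bounded on the domain, the new value of $h$ is again $O(\sqrt{\tau/A})$.

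Inside the gate we use the chart $W(t,h)=\Phi\,\phi_H^tz(-r,h)$. As in (12), the time needed to reach any real $x\in[-r,r]$ differs from its value at $h=0$ by $O(A|h|^2)$. So $W$ is analytic and bounded for $|h|\le A^{-1/2}$ and $t$ within distance 3 of $[0,\Theta_0]$.

The Jacobian of $W$ is 1. By Cauchy's estimate, $W$ and its local inverses therefore have derivatives $O(N^4)$. Lemma 1 now shows that each step of $G$ in this chart is $\sigma+O(N^{-95})$. There are at most $N$ such steps.

At the two ends of the gate, up to errors $O(N^{-90})$,
$$S^{-1}W_+(t,h)=W(t-t_1,-h),\qquad W_-(t,h)=W(t+t_0+\Theta(h),h).$$
Since $N$ is even, it follows that
$$W_-^{-1}S^{-1}G^NW_+(t,h)=\big(t+N\tau-t_0-t_1-\Theta(h),\,-h\big)+O(N^{-80}).$$

Compose this with (13) and insert (12), whose remainder is $N^{-1+o(1)}$. In the coordinates given by $\Lambda$ the result is
$$y'=2\sqrt{\tau'}\sin x-y,\qquad x'=x+a'+y'^2,$$
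up to $N^{-1+o(1)}$. This map is $D_{a'}^2R_{\tau'}$, and conjugation by $D_{a'}$ turns it into $G_{\tau',a'}$. The exact return map has Jacobian $-1$ and commutes with $S$, which gives the first assertion.

For the second assertion, note that $W_\pm$ have bounded derivatives along the real orbit $x_0$. Inside the gate, the level $H=h$ has $|w|\le C|h|/m=O(N^{-1})$, and the times of flight vary by $O(A|h|^2)=O(\tau)$. ∎

Changing $t_*$ by $2\tau$ conjugates the return map by $S^2$, which leaves it unchanged. Thus $u'$ depends continuously on $(\tau,a,u)$.

*Proof of the Proposition.* Set $a'=-\infty$ when $m\le0$. Then $\arctan(a'-a)$ is continuous on the whole class. Let
$$\chi_1=(1-|a'-a|)_+,\qquad\chi_2=(1-2|\tau'-\tau|/\tau)_+,$$
and consider the map
$$(\tau,a,u)\mapsto\big([\tau-\chi_1\arctan(\tau'-\tau)],\ [a-\arctan(a'-a)],\ \chi_1\chi_2u'\big).$$
The brackets denote projection onto the intervals (1), and a product with a vanishing cutoff is read as zero. By Lemma 4 and Montel's theorem, this is a continuous compact map of a closed bounded convex set into itself. Schauder's theorem provides a fixed point.

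At the lower end of the $a$-interval we have $m<0$, so $a'<a$. At the upper end we have $m\ge\tau$, so $\Theta_0=O(\tau^{-1/2})$ and $a'>a$. The fixed point therefore has $a'=a$, and consequently $\chi_1=1$ and $A=N^{7+o(1)}$.

At $\pi/\tau=5L$, (6) gives $|f_1|\le CN^{-4}$, so $\tau'<\tau$. At $\pi/\tau=2L$, Lemma 3 gives $|f_1|\ge N^{-3}$, so $\tau'>\tau$. Hence $\tau'=\tau$ at the fixed point. It follows that $\chi_2=1$ and $u'=u$, which is (2). ∎

&nbsp;

We now construct the invariant torus of this fixed point, by the method of MacKay and Stirnemann [18]. By Lemma 4 and Cauchy's estimate, each $G^j\Psi$ with $0\le j\le N$ has Lipschitz constant at most $C\tau$ on $\mathcal Q$. Its values lie in $[1,5]\times[-C\sqrt\tau,C\sqrt\tau]$.

Consider the continuous curves $\gamma:\mathbb R\to\mathbb R^2$ with
$$\gamma(\theta+1)=S\gamma(\theta),\qquad G\gamma(-\rho)=\gamma(0),\qquad\gamma([0,1])\subset[1,5]\times[-1,1].$$
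They form a nonempty complete metric space. Define $\tilde\gamma$ on $[0,1]$ by
$$\tilde\gamma(\rho(j+\theta))=G^j\Psi\gamma(\theta),\qquad0\le\theta\le1.$$
The pieces join because $\Psi S=G\Psi$. Since $1/\rho=N-\rho$, the second relation in (2) gives
$$\tilde\gamma(1)=G^N\Psi\gamma(-\rho)=S\Psi G\gamma(-\rho)=S\tilde\gamma(0).$$
So $\tilde\gamma$ extends to a curve in the same space. The operator $\gamma\mapsto\tilde\gamma$ is a contraction, and we let $\gamma$ be its fixed point.

The defect $G\gamma(\theta)-\gamma(\theta+\rho)$ vanishes on $[0,1-\rho]$ by construction. For $\theta=\rho\theta'$ with $-1\le\theta'\le0$, the relations (2) show that it equals
$$\Psi G\gamma(\theta'+1-\rho)-\Psi\gamma(\theta'+1).$$
Its supremum is thus at most $C\tau$ times itself, so it vanishes.

For $\nu=j+k\rho$ put $F_\nu=S^jG^k$. We have shown that $F_\nu\gamma(\theta)=\gamma(\theta+\nu)$. If $\gamma$ took some value twice, density of these translations would make it periodic. This is impossible, because $\gamma(\theta+2)=\gamma(\theta)+(2\pi,0)$. So $\Gamma=\gamma(\mathbb R)$ is a properly embedded line. The map $S$ preserves its direction and reverses the orientation of the plane, so it exchanges the two sides of $\Gamma$.

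The relation $\Psi S=G\Psi$ continues $\Psi$ analytically along all of $\Gamma$. Since $\rho^2=N\rho-1$, (2) becomes
$$\Psi\gamma(\theta)=\gamma(\rho\theta),\qquad\Psi F_\nu\Psi^{-1}=F_{\rho\nu}\quad\text{near }\Gamma.\tag{14}$$

The scaling factors follow from the form of $\Psi$. On the part of $\mathcal Q$ where $|y|\le C\sqrt\tau$,
$$D\Psi=\frac\tau\pi\left[\begin{pmatrix}1&0\\0&0\end{pmatrix}+O(\sqrt\tau)\right],\qquad\det D\Psi=N^{-7/2+o(1)}.\tag{15}$$
Hence $B=\Psi^{-1}$ has multipliers $\alpha\sim\pi/\tau\asymp\log N$ and $\beta=N^{7/2+o(1)}$ at $\gamma(0)$.

By the Poincaré–Dulac theorem there are analytic coordinates in which $B=\mathrm{diag}(\alpha,\beta)$, as in Refs. [3,4]. The only exception occurs when $\beta$ is an integer power of $\alpha$, and then one triangular monomial may remain. The Jacobian of these coordinates is $\Psi$-invariant, and hence constant.

By (15), $\Psi$ preserves the cone of chords with $|\Delta y|\le|\Delta x|$ and multiplies $\Delta x$ by at least $\tau/4$. Starting from the chord between $\gamma(0)$ and $\gamma(1)$, we find
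$$|\gamma(\rho^l)-\gamma(0)|\ge(\tau/4)^l.$$
Conversely, the modulus of continuity of $\gamma$ satisfies $\varpi(\rho\delta)\le C\tau\,\varpi(\delta)$ for $\delta\le1/2$, because an interval of length $\rho\delta$ meets at most two pieces. The optimal Hölder exponent is therefore
$$\frac{\log(1/\tau)+O(1)}{\log(1/\rho)}=(1+o(1))\frac{\log\log N}{\log N}.\tag{16}$$

For the residues, observe that $S^{-1}G_{\tau,a}$ has fixed points with $y^2=\pi-a$ and residues $\pm\sqrt{\tau(\pi-a)}$. They persist under the much smaller perturbation $P$. Choose a hyperbolic one.

By (2), $\Psi$ takes a periodic orbit of $G$ modulo $S$ into another such orbit, with conjugate monodromy. The new orbit consists of images of the old one under the contractions $G^j\Psi$, so its distance from $\Gamma$ is smaller by a factor $C\tau$. Repeating this gives orbits converging to $\Gamma$. The $l$-th orbit has stabilizer generated by $F_{\rho^l(\rho-1)}$, and all have the same hyperbolic multipliers.

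&nbsp;

So far the winding number has been $\rho$. But (14) holds for the whole group $\{F_\nu\}$, and therefore for every subgroup whose lattice is invariant under multiplication by $\rho$. We use this to reach an arbitrary $\omega$.

*Proof of the Theorem.* Put $\nu_0=-1$, $\nu_1=\omega$ and $\nu_{j+1}=a_j\nu_j+\nu_{j-1}$. Consecutive terms form a basis of $\mathbb Z+\omega\mathbb Z$, and $\nu_{j+1}/\nu_j=-[0,a_{j+1},a_{j+2},\ldots]$.

By Lagrange's theorem the continued fraction is eventually periodic, say with period $\ell_0$. Hence $\nu_{j+\ell_0}=\varepsilon\nu_j$ for all large $j$, with $0<|\varepsilon|<1$. Multiplication by $\varepsilon$ is an automorphism of the lattice.

The group $GL_2(\mathbb Z/2)$ has order 6. So for each $n\ge1$, multiplication by $\rho=\varepsilon^{6n}$ has determinant 1 and is the identity modulo 2. Its trace $N=\rho+1/\rho$ is thus even, and it tends to infinity with $n$. Apply the Proposition with this $N$.

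Write $\rho=p-q\omega$ with integers $p$ and $q\ne0$, and define
$$T=S^{2q}=F_{2q},\qquad M=S^{2p}G^{-2}=F_{2q\omega}.$$
Then $T$ is a translation in $x$, and $M$ is an analytic area-preserving map that commutes with $T$ and $S$. On the cylinder $\mathbb R^2/T$, the curve $\Gamma$ is a shearless torus of $M$ with winding number $\omega$.

By induction $U_j=F_{2q\nu_j}$. With $\ell=6n\ell_0$, (14) gives
$$\Psi^{-1}U_{j+\ell}\Psi=U_j$$
for all large $j$. Together with (15) this proves (a), and (16) proves (c).

The orbits constructed above split into periodic orbits of $M$. The monodromy of the $l$-th one is a power of a matrix with fixed hyperbolic eigenvalues. The exponent is the order of $\rho^l(\rho-1)$ modulo $2q(\mathbb Z+\omega\mathbb Z)$. This order does not depend on $l$, because $\rho$ acts as an automorphism of both lattices. The symmetry $S$ supplies the orbits on the other side of $\Gamma$. This proves (b).

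A conjugacy between two such cycles intertwines dense groups of translations, so it acts affinely on $\theta$ and preserves the exponent (16). That exponent is positive and tends to zero. Hence infinitely many of the cycles are inequivalent.

Finally let $\omega=\sqrt2-1$, and take $\rho=\omega^{2n}=p-q\omega$. The sequences $p=1,5,29,\ldots$, $q=2,12,70,\ldots$ and $N=6,34,198,\ldots$ all satisfy $z_{n+1}=6z_n-z_{n-1}$. So $N$ is even, $p$ is odd, and $q\equiv2\pmod 4$ for odd $n$. We may then take
$$T=S^q,\qquad M=S^pG^{-1},$$
and the same argument applies with $\ell=2n$. After $x$ is divided by $q\pi$, the symmetry $S^{q/2}$ becomes $(x,y)\mapsto(x+\frac12,-y)$. ∎

Table I compares the cycles for $\omega=\sqrt2-1$. The last row is determined by the constant Jacobian of $B$, so it does not depend on the point about which the torus is magnified. It shows that our cycles differ from the one in Ref. [6].

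| | integrable | Ref. [6] (numerical) | this work ($n$ odd, $n\to\infty$) |
|---|---|---|---|
| period | divides 2 | 4 | divides $2n$ |
| $\alpha$ per step | $1+\sqrt2$ | 2.4725 | $\to1$ |
| $\beta$ per step | $1+\sqrt2$ | 2.8146 | $\to(1+\sqrt2)^{7/2}$ |
| $\log(\alpha\beta)/\log(1+\sqrt2)$ | 2 | 2.20 | $\to7/2$ |

*Table I. Scaling per continued fraction step for shearless tori with $\omega=\sqrt2-1$.*

In summary, analytic critical cycles with shearless tori exist for every quadratic irrational winding number, including the golden and silver means, and there are infinitely many for each. The tail of the continued fraction therefore does not determine the critical scaling. For a tail of 2's it does not do so even among maps with the half-turn symmetry of the SNM. Our cycles also have the finer symmetry $S$, so they do not contradict the universality conjectured in Ref. [6] for the two-parameter SNM itself.

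## References

[1] D. del-Castillo-Negrete, J. M. Greene, and P. J. Morrison, Physica D **91**, 1 (1996).

[2] R. S. MacKay, Physica D **7**, 283 (1983).

[3] D. del-Castillo-Negrete, J. M. Greene, and P. J. Morrison, Physica D **100**, 311 (1997).

[4] A. Apte, A. Wurm, and P. J. Morrison, Chaos **13**, 421 (2003); Physica D **200**, 47 (2005).

[5] D. Gaidashev and H. Koch, Nonlinearity **17**, 1713 (2004).

[6] K. Fuchss, A. Wurm, and P. J. Morrison, *On a new fixed point of the renormalization group operator for area-preserving maps*, arXiv:nlin/0607021.

[7] H. Koch, Discrete Contin. Dyn. Syst. **11**, 881 (2004).

[8] G. Arioli and H. Koch, Commun. Math. Phys. **295**, 415 (2010).

[9] J. M. Greene and J.-M. Mao, Nonlinearity **3**, 69 (1990).

[10] J. Wilbrink, Nonlinearity **3**, 567 (1990).

[11] J. M. Greene, J. Math. Phys. **20**, 1183 (1979).

[12] S. Shinohara and Y. Aizawa, Prog. Theor. Phys. **100**, 219 (1998).

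[13] B. V. Chirikov, Phys. Rep. **52**, 263 (1979).

[14] P. Lavaurs, thesis, Université Paris-Sud, Orsay (1989).

[15] A. I. Neishtadt, J. Appl. Math. Mech. **48**, 133 (1984).

[16] See V. G. Gelfreich, Commun. Math. Phys. **201**, 155 (1999).

[17] Yu. B. Suris, Nonlinearity **7**, 1225 (1994); V. Gelfreich and D. Sauzin, Ann. Inst. Fourier **51**, 513 (2001).

[18] A. Stirnemann, Commun. Math. Phys. **152**, 369 (1993); R. S. MacKay, *Existence of invariant circles for infinitely renormalisable area-preserving maps*, University of Warwick preprint (2009).
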